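\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}

\newcommand{\pp}{\mathbb P}
\newcommand{\cc}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sI}{\mathcal I}
\newcommand{\sC}{\mathcal C}
\newcommand{\tC}{\widetilde C}
\newcommand{\op}[1]{\operatorname{#1}}
\numberwithin{equation}{subsection}

\title[Dimension of families of space curves]
{Halphen's problem for the dimension of families of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest dimension of a family of integral curves of degree $d$ in $\pp^3$ that lie on no surface of degree less than $s$, for all $s\ge 2$ and $d\ge 3s^2/5$ apart from finitely many pairs. This range contains Halphen's range $d>s(s-1)$. The maximum is $d^2/2s+O(d)$. We give its exact value and show that it is attained only by curves on projections of rational normal scrolls of degree $s$.

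The main step is a structure theorem: in a family of dimension greater than $\frac{29}{75}d^{3/2}+O(d)$, more than half of the parameters come from moving the curve on a fixed surface. We deduce it from an inequality for the growth of linear systems on the generic plane section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of space curves is organized by the degree of a curve and the least degree of a surface containing it. Halphen \cite{Hal} stated, and Gruson and Peskine \cite{GP1} proved, a formula for the largest \emph{genus} of a smooth curve of degree $d>s(s-1)$ lying on no surface of degree less than $s$. The other basic invariant of a family of curves is its \emph{number of parameters}. Let $\op{Ch}(d,s)$ be the subset of the Chow variety of $\pp^3$ formed by the integral curves of degree $d$ that lie on no surface of degree less than $s$. The counterpart of Halphen's problem is to find the dimension of $\op{Ch}(d,s)$ and its largest components.

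Eisenbud and Harris \cite{EH2} treated the cases $s=1$ and $s=2$. For large $d$ the largest families consist of plane curves and of curves on quadrics, and these curves also have maximal genus. Lehmann \cite{Leh1} found the order of growth of the dimension of Chow varieties in general. We know of no earlier solution for $s\ge3$. The problem is hardest when $d$ is comparable to $s^2$. Curves that move in both normal directions, such as complete intersections, then have about as many parameters as curves that move on a surface. The bounds of Perrin \cite{Per} and Lehmann \cite{Leh2} on the number of general points on a curve give the right order $d^{3/2}$ for families of the first kind, but their constants are too large to decide which kind wins.

In this paper we solve the problem for $d\ge 3s^2/5$, with finitely many exceptions. We prove (\emph{Theorem \ref{thm_main}}) that there is an absolute constant $d_0$ such that, for all $s\ge2$ and $d\ge \max(d_0,3s^2/5)$,
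$$
\dim \op{Ch}(d,s)=(m+1)(d+1)-s\binom{m+1}{2}+4s,\qquad m=\lfloor d/s\rfloor .
$$
The components of this dimension consist of curves on projections of rational normal scrolls of degree $s$. The same number is the maximum for smooth curves (\emph{Corollary \ref{cor_hilb}}). For $s\ge3$ the extremal surfaces are not normal, and in Halphen's range the extremal curves do not have maximal genus.

In \S\ref{sec_growth} we study how a space of functions on a plane curve, or on the generic plane section of a space curve, grows when it is multiplied by linear forms. We attach a 2-term complex on $\pp^2$ to such a space, and filter its cokernel by dimension of support. This gives three alternatives (\emph{Proposition \ref{prop_three}}). The result is close in spirit to the connectedness of the numerical character in \cite{GP1} and to the linear Kneser theorem of \cite{HLX}.

In \S\ref{sec_fam} we divide families of curves into two kinds according to their characteristic systems. A \emph{balanced} family has dimension at most $\frac{29}{75}d^{3/2}+O(d)$ (\emph{Theorem \ref{thm_bal}}). An \emph{unbalanced} family is fibred by large families of curves on surfaces (\emph{Proposition \ref{prop_unbal}}). The use of the normal bundle to count parameters and general points follows \cite{EH2,Per}. We also use the self-duality of $N(-2)$, which is familiar from \cite{ElH}, and differentiation with respect to a generic plane, as in \cite{GP2,Gre}.

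In \S\ref{sec_surf} we bound the number of parameters of a surface, and of the curves on it, in terms of the sectional genus. This gives a structure theorem for all large families, with no hypothesis on $s$ (\emph{Theorem \ref{thm_large}}). In \S\ref{sec_max} we construct the extremal families and finish the proof, and \S\ref{sec_ex} contains examples.

Two cases are not settled here. We do not determine the dimension for the finitely many pairs with $d<d_0$, and we have not tried to make $d_0$ small. For $d<3s^2/5$ we obtain only the upper bound of \emph{Corollary \ref{cor_all}}.

We work over $\cc$, except where another field is named. All constants implied by $O(\cdot)$ are absolute. In proving an estimate with error $O(d)$ we may therefore assume that $d$ is large.

\section{Growth of linear systems in the plane}\label{sec_growth}

In this Section $k$ is a field of characteristic $0$, and $K=k(x,y)$ is a field extension of transcendence degree at most $1$. We regard $p=[1:x:y]$ as a point of the scheme $\pp^2_k$, with residue field $K$. Let $\tau$ be the least degree of a curve in $\pp^2_k$ containing $p$. For a $k$-subspace $W$ of a $K$-vector space put
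$$W^+:=W+xW+yW.$$

\subsection{A 2-term complex}

\begin{lem}\label{lem_tf}
Let $\sF$ be a torsion free sheaf on $\pp^2_k$, and let $\nu=h^0(\sF(1))-h^0(\sF)$. Then $\nu\ge0$ and $h^0(\sF)\le\binom{\nu}{2}$.
\end{lem}

\begin{proof}
Choose a line $\Lambda$ along which $\sF$ is locally free. Let $U_t$ be the image of $H^0(\sF(t))$ in $H^0(\sF(t)|_\Lambda)$, so that $\dim U_t=h^0(\sF(t))-h^0(\sF(t-1))$. The space $U_{t+1}$ contains $H^0(\sO_\Lambda(1))\cdot U_t$. A nonzero finite dimensional space of rational sections of a vector bundle on $\Lambda$ is not stable under multiplication by an affine coordinate. Hence $\dim U_{t+1}>\dim U_t$ whenever $U_t\ne0$. Since $\dim U_1=\nu$, we get $h^0(\sF)=\sum_{t\le0}\dim U_t\le\binom\nu2$.
\end{proof}

\begin{prop}\label{prop_three}
Let $W\subset K$ be a nonzero finite dimensional $k$-subspace, and let $n=\dim W^+-\dim W$. Then at least one of the following holds:
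\begin{enumerate}[(a)]
\item $n\ge\tau$;
\item $\dim W\le\binom n2$;
\item $K$ is finite over $k$, and $[K:k]-\dim W^+\le\binom n2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be the kernel of the multiplication map $H^0(\sO(1))\otimes W\to W^+$. It defines a 2-term complex on $\pp^2_k$, with kernel $\sK$, image $\sI$ and cokernel $\sG$:
$$0\to\sK\to R\otimes\sO(-1)\to W\otimes\sO\to\sG\to0.$$
The inclusion $W\subset K$ induces a map $e\colon\sG\to p_*K$. Composing with $e$ shows that the images of $W$ in $H^0(\sG)$ and of $H^0(\sO(1))\otimes W$ in $H^0(\sG(1))$ are isomorphic to $W$ and $W^+$.

Let $i\in\{0,1\}$. Since $H^1(\sO(i-1))=H^2(\sO(i-1))=0$, we have
$$H^1(\sG(i))=H^2(\sI(i))=0,\qquad H^1(\sI(i))\cong H^2(\sK(i)).$$
Put $\kappa_i=h^2(\sK(i))=h^0(\sK^\vee(-3-i))$. Then
$$h^0(\sG)=\dim W+\kappa_0,\qquad h^0(\sG(1))=\dim W^++\kappa_1.$$
Let $\Lambda$ be a general line. Since $H^1(\sG)=0$, subtracting gives
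\begin{equation}\label{eq_n}
n=h^0(\sG(1)|_\Lambda)+(\kappa_0-\kappa_1).
\end{equation}
Both summands are nonnegative, so both are at most $n$.

Let $\sG_0\subset\sG_1\subset\sG$ be the maximal subsheaves of dimension at most $0$ and at most $1$, and let $\sF=\sG/\sG_1$. The sequence
\begin{equation}\label{eq_line}
0\to\sG_1|_\Lambda\to\sG|_\Lambda\to\sF|_\Lambda\to0
\end{equation}
is exact, and its first term has finite length. There are three cases.

Suppose that $e$ is nonzero on $\sG_0$. Then $p$ is a closed point and $\sG_0$ surjects onto $p_*K$. Hence $[K:k]\le h^0(\sG(1))=\dim W^++\kappa_1$. Lemma \ref{lem_tf} applied to $\sK^\vee(-4)$, together with \eqref{eq_n}, gives $\kappa_1\le\binom n2$. This is (c).

Suppose that $e$ is zero on $\sG_0$ but not on $\sG_1$. Then the support of the pure 1-dimensional sheaf $\sG_1/\sG_0$ contains $p$, so it has degree at least $\tau$. Hence $h^0(\sG_1(1)|_\Lambda)\ge\tau$, and \eqref{eq_n} and \eqref{eq_line} give (a).

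Suppose finally that $e$ is zero on $\sG_1$. Then $W$ injects into $H^0(\sF)$, and
$$h^0(\sF(1))-h^0(\sF)\le h^0(\sF(1)|_\Lambda)\le h^0(\sG(1)|_\Lambda)\le n.$$
Lemma \ref{lem_tf} gives (b).
\end{proof}

\subsection{Chains}

\begin{defn}
A \emph{chain} is a sequence $W_0,W_1,\dots$ of finite dimensional $k$-subspaces of $K$, almost all zero, such that $W_j^+\subset W_{j-1}$ for all $j\ge1$.
\end{defn}

\begin{cor}\label{cor_curve}
Suppose that $K$ has transcendence degree $1$. Then every chain satisfies
$$\sum_{j\ge1}\dim W_j\le\int_0^{\dim W_0}\max\Big(\frac t\tau,\sqrt{\frac t2}\Big)\,dt.$$
\end{cor}

\begin{proof}
Put $r_j=\dim W_j$. Proposition \ref{prop_three} gives $r_{j-1}-r_j\ge\min(\tau,\sqrt{2r_j})$. Hence
$$r_j\le(r_{j-1}-r_j)\max\big(r_j/\tau,\sqrt{r_j/2}\big),$$
and the right side is at most the integral over $[r_j,r_{j-1}]$.
\end{proof}

Next suppose that $[K:k]=d$ is finite. Define
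$$
\gamma(t)=\begin{cases}0& t\le0,\\ t^2/2&0\le t\le1,\\ 1-(2-t)^2/2&1\le t\le2,\\ 1&t\ge2,\end{cases}
\qquad\qquad G(u)=d\,\gamma(u/\sqrt d).
$$
The function $G$ is strictly increasing on $[0,2\sqrt d]$, and $G(u)+G(2\sqrt d-u)=d$. Its derivative is the tent function of height $\sqrt d$ with slopes $\pm1$, and
$$G'=\min\big(\sqrt{2G},\sqrt{2(d-G)}\big).$$
It follows that
\begin{equation}\label{eq_G}
G(u+1)-G(u)\le\min\Big(\sqrt d-\tfrac14,\ \sqrt{2G(u)}+\tfrac12,\ \sqrt{2(d-G(u+1))}+\tfrac12\Big).
\end{equation}

\begin{cor}\label{cor_points}
Suppose that $[K:k]=d\ge5$ and $\tau^2\ge d-1$. If a chain satisfies $\dim W_0\le G(u)$ for some $u<2\sqrt d$, then $\dim W_j\le G(u-j)$ for all $j$.
\end{cor}

\begin{proof}
Let $W\neq0$ be a subspace with $W^+\ne K$. Write $\dim W=G(v)$ and $\dim W^+=G(v')$, with $0<v\le v'<2\sqrt d$. It suffices to show that $v'\ge v+1$.

Since $K=k[x,y]$ is a field, $W^+\ne W$. So $n=G(v')-G(v)$ is positive, and $\sqrt{n(n-1)}+\frac12\le n$. Also $\tau\ge\sqrt{d-1}\ge\sqrt d-\frac14$. In cases (a) and (b) of Proposition \ref{prop_three}, the first two bounds in \eqref{eq_G} give $G(v+1)\le G(v)+n=G(v')$. In case (c), the third bound gives $G(v'-1)\ge G(v')-n=G(v)$. Either inequality implies $v'\ge v+1$.
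\end{proof}

\subsection{The generic plane section}\label{sec_generic}

Let $C\subset\pp^3$ be an integral curve of degree $d$, with normalization $\tC$. Choose coordinates such that $X_0\neq0$ on $C$, and let $x,y,z\in\cc(C)$ be the functions $X_1/X_0$, $X_2/X_0$, $X_3/X_0$. Put $k=\cc(a_0,a_1,a_2)$ and
$$\lambda=z-a_0-a_1x-a_2y.$$
The generic plane $X_0\lambda=0$ meets $\tC_k$ transversally in a single closed point $\Gamma$ of degree $d$. The local ring of $\Gamma$ is the discrete valuation ring $\sO_\lambda=\cc(C)[a_0,a_1,a_2]_{(\lambda)}$. Its residue field is $K=k(x,y)$, and $K$ contains $\cc(C)$. The general plane section of $C$ lies on a curve of degree $\tau$.

We will use Laudal's lemma \cite{Lau,GP2}: \emph{if the general plane section of an integral curve of degree $d$ lies on a curve of degree $\tau$, and $d>\tau^2+1$, then the curve lies on a surface of degree $\tau$.}

\begin{lem}\label{lem_layers}
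Let $U\subset\cc(C)$ be a finite dimensional $\cc$-subspace. There is a chain such that $W_0$ is the $k$-span of $U$ in $K$ and $\sum_j\dim_kW_j=\dim_\cc U$.
\end{lem}

\begin{proof}
Regard $U_k=U\otimes_\cc k$ as a subspace of $\sO_\lambda$. Let $W_j$ be the set of residues of $\lambda^{-j}u$ for $u\in U_k\cap\lambda^j\sO_\lambda$. These are the graded pieces of a separated filtration of $U_k$, so their dimensions add up to $\dim U$.

The derivations $\partial/\partial a_i$ preserve $U_k$ and $\sO_\lambda$. Let $u=\lambda^jw\in U_k$, with $j\ge1$ and $w\in\sO_\lambda$. Modulo $\lambda^j$, the three derivatives of $u$ are $-j\lambda^{j-1}$ times $w$, $xw$ and $yw$. Hence $W_j^+\subset W_{j-1}$.
\end{proof}

\section{Families of space curves}\label{sec_fam}

\subsection{Characteristic systems}

Let $X\subset\pp^r$ be a nonsingular projective variety. A \emph{family of curves of degree $d$} on $X$ is an irreducible locally closed subvariety $B$ of the Chow variety whose points are integral curves of degree $d$. Replacing $B$ by a dense open subset, we may assume that it is nonsingular and that the normalizations of its members form a smooth projective family $\sC\to B$.

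Let $b\in B$ be a general point, let $C$ be the corresponding curve, and let $f\colon\tC\to X$ be its normalization. Let $N$ be the quotient of $f^*T_X/T_{\tC}$ by its torsion. The following fact is standard; compare \cite{AC,EH2}.

\begin{lem}\label{lem_char}
The characteristic map $T_bB\to H^0(\tC,N)$ is injective.
\end{lem}

\begin{proof}
Two distinct integral curves of degree $d$ have at most $d^2$ common points. So a general member of $B$ is determined by its intersection with $d+1$ fixed general hyperplanes. By generic smoothness, the map sending a curve to this intersection is an immersion at $b$. Its differential factors through the characteristic map.
\end{proof}

From now on in this Section $X=\pp^3$. Let $D=\dim B$, and let $V\subset H^0(N)$ be the image of $T_bB$. For a line subbundle $L\subset N$ put $V_L=V\cap H^0(L)$.

\begin{defn}
The family is \emph{balanced} at $b$ if $\dim V_L<D/2+1$ for every line subbundle $L\subset N$. Otherwise it is \emph{unbalanced} at $b$.
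\end{defn}

In the balanced case, every $L$ satisfies
\begin{equation}\label{eq_bal}
D<2\dim(V/V_L)+2.
\end{equation}

\subsection{Balanced families}

\begin{thm}\label{thm_bal}
If a family of curves of degree $d$ in $\pp^3$ is balanced at a general point, then
$$D\le\tfrac{29}{75}\,d^{3/2}+O(d).$$
\end{thm}

\begin{proof}
\emph{Step 1: curves on a surface of low degree.} Let $\sigma$ be the least degree of a surface containing the general member. Near $b$ we can choose equations $P$ of such surfaces that vary regularly with the curve. The differential $dP$ induces a map $N\to f^*\sO(\sigma)$. It is nonzero, because by the minimality of $\sigma$ the partial derivatives of $P$ do not all vanish on $C$. Let $L$ be its kernel. Differentiating the identity $f^*P=0$ shows that $dP(V)$ consists of restrictions of forms of degree $\sigma$. Thus $\dim V/V_L\le\binom{\sigma+3}3$.

If $\sigma\le\sqrt d$, then \eqref{eq_bal} gives $D\le d^{3/2}/3+O(d)$. We may therefore assume that $\sigma>\sqrt d$. In the notation of \S\ref{sec_generic}, Laudal's lemma then gives $\tau^2\ge d-1$, so Corollary \ref{cor_points} applies.

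\smallskip
\emph{Step 2: an isotropic subspace.} We have $h^0(N)\le h^0(N(-2))+4d$, so we may assume that $H^0(N(-2))\ne0$. Trivialize $\sO(1)$ by $X_0$ and choose a trivialization of $N$ at the generic point of $\tC$. Each $H^0(N(-t))$ then becomes a subspace of $\cc(C)^2$. For $j\ge0$ let $W_j\subset K^2$ be the $k$-span of $H^0(N(-2-j))$. This is the image of the restriction to $\Gamma$. Hence
$$\dim W_j=h^0(N(-2-j))-h^0(N(-3-j)),\qquad W_{j+1}^+\subset W_j.$$
Let $a$ be the largest integer with $H^0(N(-2-a))\neq0$. Then
\begin{equation}\label{eq_sum}
D\le4d+\sum_{j=0}^a\dim W_j.
\end{equation}

We claim that $\dim W_0\le d$. The line bundle $\det N$ is a subsheaf of $\omega_{\tC}(4)$. So for $v,w\in H^0(N(-2))$, the product $v\wedge w$ is a regular 1-form. The form $(v\wedge w)/\lambda$ on $\tC_k$ has at most a simple pole at $\Gamma$ and no other pole, so its residue at $\Gamma$ is zero. This residue is the value at $(v,w)$ of a pairing
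$$K^2\times K^2\to k,\qquad (v,w)\mapsto\op{Tr}_{K/k}\big(c\cdot\det(v,w)\big),$$
for a fixed $c\in K^*$. The pairing is nondegenerate on a space of dimension $2d$, and $W_0$ is isotropic. This proves the claim.

\smallskip
\emph{Step 3: two chains.} Choose $0\ne w\in H^0(N(-2-a))$, and let $L\subset N$ be the line subbundle that it generically spans. Put $W_j'=W_j\cap Kw$, and let $W_j''$ be the image of $W_j$ in $K^2/Kw$. After identifying $Kw$ and $K^2/Kw$ with $K$, both sequences are chains. Moreover,
$$W_a'\neq0,\qquad \dim W_0'+\dim W_0''\le d.$$

Suppose first that $\dim W_0''\le d/2=G(\sqrt d)$. Let $U$ be the image of $H^0(N(-2))$ in $\cc(C)^2/\cc(C)w$. Its $k$-span is $W_0''$. By Lemma \ref{lem_layers} and Corollary \ref{cor_points},
$$\dim U\le\sum_{j\ge0}G(\sqrt d-j)\le\frac{d^{3/2}}6+\frac d2.$$
Since $\dim V/V_L\le\dim U+4d$, inequality \eqref{eq_bal} gives $D\le d^{3/2}/3+O(d)$.

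In the remaining case $\dim W_0'=G(u)$ with $0<u<\sqrt d$, and so $\dim W_0''\le G(2\sqrt d-u)$. By Corollary \ref{cor_points},
$$\dim W_j'\le G(u-j),\qquad\dim W_j''\le G(2\sqrt d-u-j).$$
In particular $a<u$, because $W'_a\ne0$. Both bounds are nonincreasing in $j$, and for $j=0$ they add up to $d$. Putting $\theta=u/\sqrt d$, we obtain from \eqref{eq_sum}
$$D\le5d+\psi(\theta)\,d^{3/2},\qquad\psi(\theta):=\int_0^\theta\big(\gamma(\theta-t)+\gamma(2-\theta-t)\big)\,dt.$$
Direct integration gives
$$\psi(\theta)=\begin{cases}\theta-\theta^3&0\le\theta\le\frac12,\\[2pt] 1-\theta+\frac13\theta^3-\frac43(1-\theta)^3&\frac12\le\theta\le1.\end{cases}$$
The first expression is increasing, and the second has derivative $(5\theta-3)(\theta-1)$. So the maximum of $\psi$ is $\psi(3/5)=29/75$. This is larger than $1/3$, and the Theorem follows in all cases.
\end{proof}

\subsection{Unbalanced families}

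\begin{prop}\label{prop_unbal}
Suppose that $B$ is unbalanced at a general point. Then there are an integer $\sigma$ and a rational map $\rho\colon B\dashrightarrow|\sO_{\pp^3}(\sigma)|$ such that
\begin{enumerate}[(i)]
\item $\rho$ sends a general curve to an integral surface containing it;
\item the general fibre of $\rho$ has dimension at least $D/2+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $L$ with $\dim V_L\ge D/2+1$, and put $l=\dim V/V_L$. Then $\dim V_L\ge l+2$. Let $\sC^j$ be the $j$-fold fibre product of $\sC$ over $B$, and let $\op{ev}_j\colon\sC^j\to(\pp^3)^j$ be the evaluation map. For general $p_1,\dots,p_j\in\tC$, the kernel of the differential of $\op{ev}_j$ at $(b,p_1,\dots,p_j)$ is isomorphic to $V(-p_1-\dots-p_j)$.

The image of $V$ in $H^0(N/L)$ has dimension $l$, so no nonzero element of it vanishes at $l$ general points. Hence
$$V(-p_1-\dots-p_j)=V_L(-p_1-\dots-p_j)\qquad\text{for }j\ge l.$$
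By generic smoothness, for $j=l,l+1,l+2$ the general fibre of $\op{ev}_j$ has dimension $\dim V_L-j$.

Let $j=l$ or $l+1$, and consider the component of the fibre of $\op{ev}_j$ through a general point $(b,p_1,\dots,p_j)$. The curves that it parametrizes sweep out an irreducible variety of dimension
$$(\dim V_L-j)+1-(\dim V_L-j-1)=2.$$
Call this surface $\Sigma(b;p_1,\dots,p_j)$. Omitting a point enlarges the set of curves. Therefore, for each $i$,
$$\Sigma(b;p_1,\dots,p_{l+1})\subset\Sigma(b;p_1,\dots,\widehat{p_i},\dots,p_{l+1}).$$
Both sides are irreducible surfaces, so they are equal. Thus the surface is independent of each $p_i$ and depends only on $b$. This defines $\rho$ and proves (i).

By construction, $\rho$ is constant on the image in $B$ of each component of a general fibre of $\op{ev}_l$. So $\ker d\rho_b$ contains $V_L(-p_1-\dots-p_l)$ for general $p_1,\dots,p_l$. Evaluations at $l+1$ general points are linearly independent on $V_L$. Hence the $l+1$ subspaces obtained by imposing all but one of these conditions span $V_L$. It follows that $\ker d\rho_b\supset V_L$, and generic smoothness gives (ii).
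\end{proof}

\section{Curves moving on surfaces}\label{sec_surf}

In this Section $\Sigma\subset\pp^3$ is an integral surface of degree $\sigma\ge2$, with arbitrary singularities, and $Y\to\Sigma$ is a resolution. Let $H\subset Y$ be the preimage of a general plane. It is a nef and big divisor, and it is the normalization of an integral plane curve of degree $\sigma$. We call its genus $\pi$ the \emph{sectional genus} of $\Sigma$. By the Kawamata--Viehweg vanishing theorem, the restriction map $H^1(\sO_Y)\to H^1(\sO_H)$ is injective.

\subsection{Curves on a fixed surface}

Define
\begin{equation}\label{eq_phi}
\varphi(d,\sigma)=\sum_{j\ge0}\max(d-j\sigma+1,0),\qquad\delta(d,\sigma)=\varphi(d,\sigma)+4\sigma.
\end{equation}
The nonzero terms of the sum are those with $j\le\lfloor d/\sigma\rfloor$. Comparison with an integral gives
\begin{equation}\label{eq_phibd}
\frac{d^2}{2\sigma}\le\varphi(d,\sigma)\le\frac{d^2}{2\sigma}+2d+1.
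\end{equation}

\begin{lem}\label{lem_curves}
Consider a family of curves of degree $d$ contained in $\Sigma$, of dimension $D_1\ge1$.
\begin{enumerate}[(i)]
\item If $2\pi\le d$, then $D_1\le\varphi(d,\sigma)-1+\pi-\pi(d-\pi)/\sigma$.
\item If $2\pi\ge d$, then $D_1\le d^2/4\sigma+O(d)$.
\item If $\sigma<2\sqrt d$ and $2\pi\ge d-19\sigma$, then $D_1\le d^{3/2}/6+O(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
The curves sweep out $\Sigma$. So the strict transforms of the general members form a $D_1$-dimensional family of divisors $C\subset Y$ with $H\cdot C=d$. The map $\op{Pic}^0(Y)\to\op{Pic}^0(H)$ has finite kernel, and $C|_H$ is effective of degree $d$. Hence the image of the family in $\op{Pic}(Y)$ has dimension at most $\min(\pi,d)$. Put $r_j=h^0(H,\sO_H(C-jH))$ for a general $C$. Restricting repeatedly to $H$ gives $h^0(\sO_Y(C))\le\sum_{j\ge0}r_j$. Therefore
\begin{equation}\label{eq_D1}
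D_1\le\min(\pi,d)-1+\sum_{j\ge0}r_j.
\end{equation}

We have $r_j=0$ if $j\sigma>d$. Otherwise the Riemann--Roch and Clifford theorems give
$$r_j\le d-j\sigma+1-\min\Big(\pi,\frac{d-j\sigma}2\Big).$$
The minimum is nonincreasing in $j$, so
$$\sum_{j\ge0}r_j\le\varphi(d,\sigma)-\frac1\sigma\int_0^d\min(\pi,t/2)\,dt.$$
The integral equals $\pi(d-\pi)$ if $2\pi\le d$, and $d^2/4$ if $2\pi\ge d$. With \eqref{eq_phibd} and \eqref{eq_D1}, this proves (i) and (ii).

In case (iii) we have $\sigma^2\ge2\pi\ge d-38\sqrt d$. Hence
$$\sigma\ge\sqrt d-O(1),\qquad r_0\le\max(d-\pi,d/2)+1\le d/2+O(\sqrt d).$$
The spaces $H^0(\sO_H(C-jH))$ form a chain in the function field of a plane curve of degree $\sigma$. For $0\le t\le r_0$ we have $t/\sigma\le(1+O(d^{-1/2}))\sqrt{t/2}$. So Corollary \ref{cor_curve} gives
$$\sum_{j\ge1}r_j\le\big(1+O(d^{-1/2})\big)\frac{(2r_0)^{3/2}}6\le\frac{d^{3/2}}6+O(d).$$
Now (iii) follows from \eqref{eq_D1}.
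\end{proof}

\subsection{Families of surfaces}\label{sec_famsurf}

We use two classification theorems.
\begin{itemize}
\item (Del Pezzo; see \cite{EH1}.) A nondegenerate integral surface of degree $\sigma\ge2$ in $\pp^{\sigma+1}$ is a rational normal scroll, possibly a cone, or the Veronese surface in $\pp^5$.
\item (Hartshorne \cite{Har}.) Suppose that a nonsingular curve $H$ of genus $\pi$ on a nonsingular projective surface $Y$ has $H^2>4\pi+5$. Then there is a birational map from $Y$ to a geometrically ruled surface that is an isomorphism near $H$ and takes $H$ to a section.
\end{itemize}

Let $E=\sO(e_1)\oplus\sO(e_2)$ on $\pp^1$, with $0\le e_1\le e_2$ and $e_1+e_2=\sigma$. Consider the quadruples of sections of $E$ that define a morphism $\pp(E)\to\pp^3$ birational onto its image. They form an open subset of a vector space of dimension $4(\sigma+2)$. The automorphism group of the pair $(\pp^1,E)$ acts freely on this set and does not change the image. This group has dimension $7$ if $e_2-e_1\le1$, and larger dimension otherwise.

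If $e_2-e_1\le1$, we write $Y_\sigma=\pp(E)$ and call the image a \emph{projected scroll} of degree $\sigma$. For general sections the morphism is a general projection of a nonsingular rational normal scroll, so it is finite and birational onto its image. Then $Y_\sigma$ is the normalization of the image, and it has at most two rulings. Hence the projected scrolls of degree $\sigma$ form an irreducible family of dimension exactly $4\sigma+1$.

\begin{lem}\label{lem_surfaces}
Consider an irreducible subvariety of $|\sO_{\pp^3}(\sigma)|$, of dimension $D_2$, whose general member $\Sigma$ is integral of sectional genus $\pi$.
\begin{enumerate}[(i)]
\item If $\pi=0$, then $D_2\le4\sigma+1$. Equality holds only if $\Sigma$ is a general projected scroll.
\item If $\pi\ge1$, then $D_2\le4\sigma+12\pi+7+\pi^2/\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Here $H^1(\sO_Y)=0$, so $h^0(\sO_Y(H))=\sigma+2$. The complete system $|H|$ maps $Y$ birationally onto a surface of degree $\sigma$ in $\pp^{\sigma+1}$. If this is a scroll, the count above applies. If it is the Veronese surface, then $\sigma=4$ and $\Sigma$ is parametrized by four ternary quadrics. In that case $D_2\le24-9<17$.

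(ii) Suppose first that $\sigma>4\pi+5$. By Hartshorne's theorem, $\Sigma$ is swept out by lines that form an integral curve of geometric genus $\pi$ in the Grassmannian $\op{Gr}(2,4)$. A general line meets $\sigma$ of them, so this curve has Pl\"ucker degree $\sigma$. Its bundle $N$ is globally generated, of rank $3$ and degree at most $4\sigma+2\pi-2$. A globally generated bundle on a curve has $h^0\le\deg+\op{rank}$. The curve determines $\Sigma$, so Lemma \ref{lem_char} gives $D_2\le4\sigma+2\pi+1$.

Now suppose that $\sigma\le4\pi+5$. Over a dense open subset of the family choose a simultaneous resolution, and let $g\colon Y\to\pp^3$ be a general member. Taking the exterior product with $\wedge^2dg$ gives a map $g^*T_{\pp^3}/T_Y\to\omega_Y(4H)$ with torsion kernel. We obtain a characteristic map from the tangent space of the family to $H^0(\omega_Y(4H))$. It is injective: if a tangent vector is in the kernel, then the corresponding derivative of the equation of $\Sigma$ vanishes on $\Sigma$. By Kawamata--Viehweg vanishing and Riemann--Roch,
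$$D_2\le\chi(\sO_Y)+6\sigma+4\pi-4\le p_g(Y)+6\sigma+4\pi-3.$$
Restricting repeatedly to $H$ and applying Clifford's theorem, we find
$$p_g(Y)\le\sum_{j\ge1}h^0(\omega_H(-jH))\le\sum_{j\ge1}\max\Big(\pi-\frac{j\sigma}2,0\Big)\le\frac{\pi^2}\sigma.$$
Since $2\sigma\le8\pi+10$, the Lemma follows.
\end{proof}

\subsection{Large families}

\begin{thm}\label{thm_large}
There is an absolute constant $A$ with the following property. Let $B$ be a family of nonplanar curves of degree $d$ in $\pp^3$, of dimension
$$D>\tfrac{29}{75}\,d^{3/2}+Ad.$$
Then the general member lies on an integral surface of some degree $\sigma$ with
$$2\le\sigma<2\sqrt d,\qquad D\le\delta(d,\sigma).$$
If equality holds, then this surface is a general projected scroll, and the curve moves on it in a family of dimension $\varphi(d,\sigma)-1$.
\end{thm}

\begin{proof}
We take $A$ larger than the constants in Theorem \ref{thm_bal} and in the estimates below. Then $B$ is unbalanced at a general point. Let $\rho$ be the map of Proposition \ref{prop_unbal}. Let $D_1$ and $D_2$ be the dimensions of its general fibre and of its image, and let $\sigma$ and $\pi$ be the degree and sectional genus of a general surface in the image. Thus $\sigma\ge2$ and
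$$D=D_1+D_2\le2D_1.$$
If $2\pi\le d$, we add the bounds of Lemmas \ref{lem_curves}(i) and \ref{lem_surfaces}. Using $13\pi+6\le19\pi$ when $\pi\ge1$, we get
\begin{equation}\label{eq_key}
D\le\delta(d,\sigma)-\pi\Big(\frac{d-2\pi}\sigma-19\Big).
\end{equation}

Suppose that $\sigma\ge2\sqrt d$. We have three cases:
\begin{itemize}
\item If $2\pi\ge d$, then Lemma \ref{lem_curves}(ii) gives $D\le2D_1\le d^{3/2}/4+O(d)$.
\item If $2\pi\le d$ and $\sigma\le d$, then \eqref{eq_key} and \eqref{eq_phibd} give $D\le d^{3/2}/4+O(d)$.
\item If $2\pi\le d$ and $\sigma>d$, then Lemma \ref{lem_curves}(i) gives $D\le 2D_1=O(d)$.
\end{itemize}
Each contradicts the hypothesis, so $\sigma<2\sqrt d$.

If $2\pi\ge d-19\sigma$, then Lemma \ref{lem_curves}(iii) gives $D\le d^{3/2}/3+O(d)$, which is again impossible. Hence $d-2\pi>19\sigma$. Now \eqref{eq_key} shows that $D\le\delta(d,\sigma)$, with strict inequality unless $\pi=0$. If $\pi=0$ and equality holds, then it holds in both Lemma \ref{lem_curves}(i) and Lemma \ref{lem_surfaces}(i).
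\end{proof}

Combining Theorem \ref{thm_large} with \eqref{eq_phibd}, we obtain

\begin{cor}\label{cor_all}
For all $d\ge1$ and $s\ge2$,
$$\dim\op{Ch}(d,s)\le\max\Big(\frac{d^2}{2s},\ \frac{29}{75}\,d^{3/2}\Big)+O(d).$$
\end{cor}\qed

\section{The maximal dimension}\label{sec_max}

\subsection{Curves on projected scrolls}\label{sec_scroll}

Let $g\colon Y_s\to\Sigma\subset\pp^3$ be a general projected scroll of degree $s\ge2$. Let $H$ be the plane class, which is very ample on $Y_s$, and let $F$ be the class of a ruling. The divisor classes of degree $d$ on $Y_s$ are
$$M_a=aH+(d-as)F,\qquad a\in\mathbb Z.$$
Pushing forward to $\pp^1$, we find for $a\ge0$ that
\begin{equation}\label{eq_chi}
\chi(M_a)=\sum_{j=0}^a(d-js+1).
\end{equation}
The surface $Y_s$ is $\pp^1\times\pp^1$ or the blow-up of $\pp^2$ at a point, so nef classes have no higher cohomology. Comparing \eqref{eq_chi} with \eqref{eq_phi}, we see that a nef class $M_a$ has $h^0(M_a)=\varphi(d,s)$ if and only if
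\begin{equation}\label{eq_a}
a=\lfloor d/s\rfloor\quad\text{or}\quad a=\lfloor(d+1)/s\rfloor.
\end{equation}

\begin{prop}\label{prop_exist}
Suppose that $d\ge s\ge2$ and $\varphi(d,s)\ge\binom{s+3}3$. Then $\op{Ch}(d,s)$ contains a family of smooth curves of dimension $\delta(d,s)$.
\end{prop}

\begin{proof}
Let $M=M_m$ with $m=\lfloor d/s\rfloor$. This class is very ample, and $\dim|M|=\varphi(d,s)-1$. Since $g$ is finite and birational, the subschemes of length $2$ in $Y_s$ that it contracts form a family of dimension at most $1$. Each of them imposes two conditions on $|M|$. So a general $C\in|M|$ is smooth and connected, and $g$ embeds it in $\pp^3$.

The surfaces of degree $s$ other than $\Sigma$ cut out on $Y_s$ a linear system of dimension $\binom{s+3}3-2$. Each of its members contains only finitely many elements of $|M|$. By hypothesis $\dim|M|$ is larger, so for general $C$ the surface $\Sigma$ is the only one of degree $s$ that contains $g(C)$. In particular $g(C)$ lies on no surface of lower degree. Moreover $g(C)$ determines $\Sigma$. As $\Sigma$ varies, we therefore obtain a family of dimension $(4s+1)+(\varphi(d,s)-1)=\delta(d,s)$.
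\end{proof}

\subsection{Proof of the main theorem}

Suppose that $s\ge2$ and $d\ge3s^2/5$, and that $d$ is larger than a suitable absolute constant. By \eqref{eq_phibd},
\begin{equation}\label{eq_range}
\varphi(d,s)\ge\frac{d^2}{2s}\ge\max\Big(\frac9{50}\,s^3,\ \sqrt{\frac3{20}}\;d^{3/2}\Big).
\end{equation}
Since $9/50>1/6$, we have $\varphi(d,s)\ge\binom{s+3}3$ for all but finitely many $s$. For the remaining $s$ the same inequality holds because $d$ is large. So Proposition \ref{prop_exist} gives $\dim\op{Ch}(d,s)\ge\delta(d,s)$.

Conversely, let $B\subset\op{Ch}(d,s)$ be a family of dimension $D\ge\delta(d,s)$. Since $3/20>(29/75)^2$, inequality \eqref{eq_range} shows that Theorem \ref{thm_large} applies to $B$. Hence $D\le\delta(d,\sigma)$ for some $\sigma$ with $s\le\sigma<2\sqrt d$.

If $3(t+1)\le d$, then comparing the terms $j=1,2,3$ in \eqref{eq_phi} gives
$$\delta(d,t)-\delta(d,t+1)\ge1+2+3-4>0.$$
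So $\delta(d,t)$ is strictly decreasing for $t\le2\sqrt d$. It follows that $\sigma=s$ and $D=\delta(d,s)$. By the last part of Theorem \ref{thm_large}, the general member of $B$ is the image of an irreducible curve on $Y_s$ that moves in a family of dimension $\varphi(d,s)-1$. Its class is nef, so it is $M_a$ with $a$ as in \eqref{eq_a}. This proves

\begin{thm}\label{thm_main}
There is an absolute constant $d_0$ with the following property. Let $s\ge2$ and $d\ge\max(d_0,3s^2/5)$, and put $m=\lfloor d/s\rfloor$. Then the integral curves of degree $d$ in $\pp^3$ lying on no surface of degree less than $s$ form a set of dimension
$$\dim\op{Ch}(d,s)=\delta(d,s)=(m+1)(d+1)-s\binom{m+1}2+4s.$$
The general member of every component of this dimension is the image of a curve of class $aH+(d-as)F$ on a general projected scroll of degree $s$, where $a=\lfloor d/s\rfloor$ or $a=\lfloor(d+1)/s\rfloor$.
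\end{thm}\qed

Since $s(s-1)+1\ge3s^2/5$ for every $s$, the Theorem covers all but finitely many pairs with $s\ge2$ in Halphen's range. The curves of Proposition \ref{prop_exist} are smooth, and the Hilbert--Chow map is injective on smooth curves. This gives

\begin{cor}\label{cor_hilb}
For $d$ and $s$ as in Theorem \ref{thm_main}, consider the components of the Hilbert scheme of $\pp^3$ whose general member is a smooth connected curve of degree $d$, of any genus, lying on no surface of degree less than $s$. Their largest dimension is $\delta(d,s)$.
\end{cor}\qed

\begin{rmk}
By adjunction on $Y_s$, the extremal curves have genus
$$\frac{d^2}{2s}-\frac d2-\frac ds+O(s).$$
For $d>s(s-1)$, the maximal genus is \cite{GP1}
$$\frac{d^2}{2s}+\frac{d(s-4)}2+1-\frac{r(s-r)(s-1)}{2s},\qquad 0\le r<s,\quad s\mid d+r.$$
So for $s\ge3$ and large $d$ in this range, the curves with the most parameters are not the curves of maximal genus.
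\end{rmk}

\section{Examples}\label{sec_ex}

\subsection{Quadrics}
For $s=2$ the projected scrolls are the smooth quadrics, and
$$\delta(d,2)=\lfloor(d+2)^2/4\rfloor+8.$$
This is the dimension of the family of curves of type $(\lfloor d/2\rfloor,\lceil d/2\rceil)$ for large $d$, in agreement with \cite{EH2}. Some lower bound on $d$ is needed in Theorem \ref{thm_main}. Indeed $\delta(4,2)=17$, whereas nonplanar integral quartics depend on $16$ parameters.

\subsection{Cubics}
Let $s=3$ and $d=3m$ with $m\ge4$. The complete intersections of a cubic and a surface of degree $m$ have maximal genus and depend on $3\binom{m+1}2+19$ parameters. The curves of Proposition \ref{prop_exist} lie on ruled cubics with a double line and depend on
$$\delta(3m,3)=3\binom{m+1}2+m+13$$
parameters. The second family is larger as soon as $m\ge7$.

\subsection{Complete intersections of type $(s,s)$}
Let $d=s^2$. The complete intersections of two surfaces of degree $s$ form a balanced family, of dimension
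$$2\binom{s+3}3-4=\frac{d^{3/2}}3+O(d).$$
So the constant $29/75$ in Theorem \ref{thm_bal} cannot be replaced by one smaller than $1/3$. By Theorem \ref{thm_main}, for large $s$ the largest family in $\op{Ch}(s^2,s)$ has dimension
$$\delta(s^2,s)=\tfrac12(s+1)(s^2+2)+4s,$$
which is asymptotically $3/2$ times as large.

\end{document}
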